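\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hearing the analyticity of a convex drum]{Growth of Marvizi--Melrose Invariants and Hearing the Analyticity of a Convex Drum}
\author{Claude}
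\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two smooth convex planar domains of positive curvature have the same Dirichlet (or Neumann) spectrum, and one of them is real analytic, then so is the other. The same holds for every Gevrey class. No symmetry, genericity, or closeness to a disk is assumed. The main step is a characterization of boundary regularity by the Marvizi--Melrose invariants $c_k$: the boundary is Gevrey of order $s\ge1$ if and only if $|c_k|\le C^k((2k)!)^s$. It rests on a perturbation expansion for $c_k$, with bounds uniform in $k$, obtained from finite-dimensional truncations of the equation for invariant curves.

We also show that the $c_k$ are spectral invariants for all such domains, without the noncoincidence condition of Marvizi and Melrose.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Kac's problem \cite{Ka66} asks what the eigenvalues of the Laplacian on a bounded domain $\Omega\subset\bbR^2$ reveal about its shape. Several of the strongest positive answers concern real analytic domains. In particular, Zelditch \cite{Ze00}, \cite{Ze09} recovers the Taylor series of a symmetric boundary at the ends of a bouncing ball orbit, under generic assumptions, and then obtains the domain by analytic continuation. An argument of this kind needs \emph{both} of the domains being compared to be analytic. It therefore leaves open whether an analytic drum can sound like a drum that is only $C^\infty$, that is, whether analyticity is itself determined by the spectrum. We refer to the surveys \cite{DH13}, \cite{Ze04} for this circle of questions.

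For Hill's operator the answer is classical: the potential is analytic precisely when the spectral gaps shrink exponentially \cite{Tr77}, and there are counterparts for Gevrey and other classes \cite{DM02}, \cite{Po11}. For planar domains, the results known to us stop at the $C^\infty$ level. Heat invariants bound each Sobolev norm of the curvature, and isospectral sets are $C^\infty$ compact \cite{Me83}, \cite{OPS88}. Beyond that, analyticity is audible in the special cases where the entire domain is, namely disks and ellipses of small eccentricity \cite{HZ22}.

Here we answer the question affirmatively for all convex domains of positive curvature (Theorem \ref{t5.4}). We use the invariants introduced by Marvizi and Melrose \cite{MM82}. If $L$ is the perimeter of $\Omega$ and $T_q$ is the largest perimeter of an inscribed convex $q$-gon, then
\begin{equation}\label{1.1}
L-T_q\underset{q\to\infty}{\sim}\frac{\gamma}{q^2}\bigg(1+\sum_{k\ge1}c_k\Big(\frac{2\pi}q\Big)^{2k}\bigg),\qquad
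\gamma=\frac1{24}\bigg(\int_{\partial\Omega}\kappa^{2/3}\,d\ell\bigg)^3,
\end{equation}
where $\kappa$ is the curvature and $\ell$ is arclength. The first few coefficients are computed in \cite{MM82}, \cite{So15}. Vig \cite{Vi23} studied their highest-derivative terms in connection with $C^\infty$ compactness; this is the earlier work closest to ours. Analyticity requires, in addition, sharp control of all the remaining terms as $k\to\infty$.

There are two steps. First, we show in Theorem \ref{t4.1} that, for every $s\ge1$,
\begin{equation}\label{1.2}
\partial\Omega\text{ is Gevrey of order }s\quad\Longleftrightarrow\quad |c_k|\le C^k((2k)!)^s\text{ for some $C$ and all $k\ge1$}.
\end{equation}
The case $s=1$ is real analyticity. To see the mechanism, expand $c_k$ in the Fourier coefficients $a_N$ of $\frac13\log\kappa$, taken in Lazutkin's parameter. The resonance of the $N$th mode with $N$-gons contributes a term of size $k(N/2\pi)^{2k}|a_N|^2$, with a sign independent of $N$. We prove in Theorem \ref{t3.3} that a nonlinear term $a_{N_1}\cdots a_{N_n}$ has a coefficient essentially no larger than $(M/2\pi)^{2k}$, where $M=\frac12\sum|N_i|$. The factor $\frac12$, with no loss, allows these terms to be summed against exponential weights, and the extra factor $k$ then makes the quadratic term dominant.

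Second, we show in Theorem \ref{t5.3} that the spectrum determines the $c_k$. In \cite{MM82} this is proved under a noncoincidence condition on the lengths of periodic trajectories. We dispense with that condition by means of Yomdin's quantitative Sard theorem \cite{Yo83}.

Two further tools are borrowed: the factorization of the linearized invariant curve equation, as presented by Levi and Moser \cite{LM01}, and the use of truncated submultiplicative weights, familiar from the theory of Hill's operator \cite{DM02}, \cite{Po11}. We emphasize that positive curvature is assumed for both domains. Nonconvex domains are not treated.

{\bf Plan of the paper.} Section \ref{s2} identifies the series in \eqref{1.1} with a formal critical value. Section \ref{s3} estimates its dependence on the Fourier coefficients. Section \ref{s4} proves \eqref{1.2}, and Section \ref{s5} contains the spectral results.

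\section{A formal expansion for the lengths of billiard polygons}\label{s2}

Our standing assumption is the following.

\begin{hypothesis}\label{h2.1}
$\Omega\subset\bbR^2$ is a bounded convex domain with $C^\infty$ boundary of everywhere positive curvature $\kappa$.
\end{hypothesis}

A \emph{simple $q$-gon} is a periodic billiard trajectory with $q$ vertices which winds once around $\partial\Omega$, in either direction. Let $I_q=[t_q,T_q]$ be the smallest interval containing the lengths of all simple $q$-gons. We recall from \cite{MM82} that \eqref{1.1} holds and that
\begin{equation}\label{2.1}
T_q-t_q=O(q^{-n})\quad\text{for every }n.
\end{equation}

\subsection{The generating function}
The $c_k$ are invariant under dilations. In Sections \ref{s2}--\ref{s4} we may therefore assume that $\int\kappa^{2/3}d\ell=2\pi$. We parametrize $\partial\Omega$ by Lazutkin's coordinate \cite{La73} $x\in\bbR/2\pi\bbZ$, $dx=\kappa^{2/3}d\ell$, and put
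\begin{equation}\label{2.2}
f(x)=\tfrac13\log\kappa=\sum_{N\in\bbZ}a_Ne^{iNx}.
\end{equation}
Then $d\ell/dx=e^{-2f}$, and the tangent angle $\theta$ satisfies $d\theta/dx=e^f$.

Let $S(x,y)$ be $24$ times the difference between the arc and the chord from $x$ to $x+y$. The square of the chord is the double integral of $\cos(\theta-\theta')\,d\ell\,d\ell'$ over the arc. Hence, for small $y>0$,
\begin{equation}\label{2.3}
S(x,y)=y^3F(\varphi,\eps),\qquad \varphi(t)=f(x+ty)-f(x),\qquad \eps=y^2e^{2f(x)},
\end{equation}
where, with $\Theta(t)=\int_0^te^{\varphi}$,
\begin{align*}
F&=\frac{24F_1F_2}{1+(1-\eps F_2)^{1/2}},\qquad F_1=\int_0^1e^{-2\varphi(t)}\,dt,\\
F_2&=F_1^{-2}\int_0^1\!\!\int_0^1e^{-2\varphi(t)-2\varphi(t')}\,
\frac{1-\cos\big(\eps^{1/2}(\Theta(t)-\Theta(t'))\big)}{\eps}\,dt\,dt'.
\end{align*}
These formulas make sense for $\varphi\in C([0,1];\cA)$ and $\eps\in\cA$, where $\cA$ is any commutative unital Banach algebra. They define a bounded holomorphic function on a ball about $(0,0)$, with radius and bound independent of $\cA$.

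For real $\varphi$ one has $F(\varphi,0)=12\min_c\int_0^1e^{-2\varphi}(\Theta-c)^2dt$. Differentiating at $\varphi=0$ gives
\begin{equation}\label{2.4}
F=1+\Lambda\varphi+O\big(\|\varphi\|^2+\|\eps\|\big),\qquad
\Lambda\varphi=\int_0^1\big(3-36(t-\tfrac12)^2\big)\varphi(t)\,dt.
\end{equation}
The functional $\Lambda$ annihilates $1$ and $t$. In particular,
\begin{equation}\label{2.5}
S(x,y)=y^3+y^5r(x,y)\quad\text{with $r$ smooth}.
\end{equation}

\subsection{The formal variational problem}
We will carry out one construction in three algebras. The first is $C^\infty(\bbR/2\pi\bbZ)$, with $\partial=d/dx$ and the mean value $\av{\,\cdot\,}$.

The second is the algebra $\cS$ of power series $\sum_{P,Q\ge0}g_{PQ}z^Pw^Q$ with rapidly decreasing coefficients. Here
\[
\partial(z^Pw^Q)=i(P-Q)z^Pw^Q,
\]
and $\av{\,\cdot\,}$ retains the terms with $P=Q$. Put $\zeta_N=z^N$ and $\zeta_{-N}=w^N$ for $N\ge0$. In $\cS$ we take $f=\sum a_N\zeta_N$.

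The third is the finite-dimensional quotient
\[
\cA_M=\bbC[z,w]/(z^{M+1},w^{M+1}),\qquad M\ge0,
\]
with the induced operations and $f=\sum_{|N|\le M}a_N\zeta_N$.

The substitution $z=e^{ix}$, $w=e^{-ix}$ and the quotient map $\cS\to\cA_M$ are homomorphisms which respect $\partial$, $\av{\,\cdot\,}$, and $f$. In each algebra, $\av{\,\cdot\,}$ projects onto $\ker\partial$ and is linear over $\ker\partial$, and $\partial$ is invertible on the range of $\Pi=I-\av{\,\cdot\,}$.

Let $\cR$ be any of the three algebras. In $\cR[[\omega]]$ we write
\[
g_\pm=e^{\pm\omega\partial}g,\qquad Dg=\frac{g_+-g}\omega,\qquad D^*g=\frac{g_--g}\omega,\qquad
f(x+u)=\sum_{j\ge0}\frac{u^j\partial^jf}{j!},
\]
the last for $u\in\omega\cR[[\omega]]$. Note that $\av{g_1D^*g_2}=\av{g_2Dg_1}$. Guided by \eqref{2.3}, with $x$ replaced by $x+v$ and $y=\omega(1+\eta)$, we define
\begin{equation}\label{2.6}
\begin{gathered}
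\cL(v,\eta)=(1+\eta)^3F(\varphi,\eps)=(1+\eta)^3+R(v,\eta),\\
\varphi(t)=f\big(x+v+t\omega(1+\eta)\big)-f(x+v),\qquad \eps=\omega^2(1+\eta)^2e^{2f(x+v)}.
\end{gathered}
\end{equation}
By \eqref{2.4}, $R$ is divisible by $\omega^2$. Subscripts $v,\eta$ will denote partial derivatives. The Euler--Lagrange expression of $\av{\cL(v,Dv)}$ is
\[
\cE=\cL_v+D^*\cL_\eta,\qquad\text{evaluated at }\eta=Dv.
\]
With $p=1+\partial v$, the chain rule reads $\partial\cL=\cL_vp+\cL_\eta Dp$. Thus $\av{p\cE}=0$. Since $\av p=1$, it follows that
\begin{equation}\label{2.7}
\Pi\cE=0\quad\text{implies}\quad\cE=0.
\end{equation}

For $v=\sum_{j\ge1}v_j\omega^j$, the coefficient of $\omega^j$ in $\cE$ equals $-6\partial^2v_j$ plus an expression in $f,v_1,\dots,v_{j-1}$. So there is exactly one $v\in\omega\cR[[\omega]]$ with $\av v=0$ and $\cE=0$. For this $v$ we set
\begin{equation}\label{2.8}
B(\omega)=\av{\cL(v,Dv)}.
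\end{equation}
By uniqueness, the two homomorphisms above carry $B$ to $B$.

\begin{lemma}\label{l2.2}
Assume Hypothesis \ref{h2.1}. For $\cR=C^\infty(\bbR/2\pi\bbZ)$ one has $B(\omega)=1+\sum_{k\ge1}c_k\omega^{2k}$.
\end{lemma}
\begin{proof}
Fix $K\ge2$, let $v^{K}$ and $B^K$ be the truncations after order $\omega^K$, and take $\omega=2\pi/q$ with $q$ large. For $x_q=x_0+2\pi$ the sum
\[
\cW=\sum_{j=0}^{q-1}S(x_j,x_{j+1}-x_j)
\]
is $24$ times the difference between $L$ and the perimeter of the polygon with vertices $x_j$. Consider the configuration $x_j=\xi+j\omega+v^K(\xi+j\omega)$. Every value of $x_0$ arises from some $\xi$. Uniformly in $\xi$,
\[
\partial\cW/\partial x_j=O(\omega^{K+4}),\qquad \cW=q\omega^3\big(B^K(\omega)+O(\omega^{K+1})\big).
\]
This follows from Taylor's formula, the equation $\cE=0$, and the fact that Riemann sums of smooth periodic functions converge faster than any power of $q^{-1}$.

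Now keep $x_0$ fixed and consider the convex set on which all gaps $x_{j+1}-x_j$ lie in $[\omega/2,2\omega]$. There $S_{yy}\ge2\omega$, $S_{xy}=O(\omega^4)$, and $S_{xx}=O(\omega^5)$, by \eqref{2.5}. A variation with $\delta_0=\delta_q=0$ satisfies $\sum(\delta_{j+1}-\delta_j)^2\ge c\,\omega^2\sum\delta_j^2$. Hence the Hessian of $\cW$ is at least $c'\omega^3$ on this set. Consequently $\cW$ has a unique minimum there, at an interior point within distance $O(\omega^K)$ of the above configuration, and the two values of $\cW$ differ by $O(\omega^{2K+3})$.

The minimum value is a smooth periodic function of $x_0$, and a critical point of this function yields a simple $q$-gon. By \eqref{2.1}, $24(L-T_q)=q\omega^3(B^K(\omega)+O(\omega^{K+1}))$. It remains to compare with \eqref{1.1}.
\end{proof}

\section{Finite-dimensional truncations}\label{s3}

By Lemma \ref{l2.2},
\begin{equation}\label{3.1}
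c_k=\sum_{M\ge0}P_{k,M},
\end{equation}
where $P_{k,M}$ is the coefficient of $\omega^{2k}(zw)^M$ in the series $B$ for $\cS$. The sum converges absolutely, and $P_{k,M}$ can be computed in $\cA_M$. There, as we now show, the series $B$ converges almost up to the first resonance $\omega=2\pi/M$.

\subsection{Convergence of the truncated series}
Let $M\ge1$, and give $\cA_M$ the Banach algebra norm $\|g\|=\sum|g_{PQ}|$. Then $\|\partial\|\le M$. Fix $A>0$ and regard the $a_N$, $|N|\le M$, as independent complex variables subject to
\begin{equation}\label{3.2}
|a_0|<A,\qquad\sum_{N}N^4|a_N|<A.
\end{equation}
Let
\begin{equation}\label{3.3}
\rho=2\pi/(M+m),
\end{equation}
where $m=m(A)\ge1$ will be chosen large. \emph{Throughout this section, constants and $O$-symbols depend on $A$ only, and in particular not on $M$.}

For $|\omega|\le\rho$ the automorphisms $e^{\pm\omega\partial}$ have norm at most $e^{2\pi}$. If $0<|\nu|\le M$, then $|\nu\omega|\le2\pi-|\omega|$, so the distance from $\nu\omega$ to $2\pi\bbZ$ is at least $|\omega|$. Therefore $|e^{i\nu\omega}-1|\ge c|\omega|$. It follows that $D$ and $D^*$ are invertible on the range of $\Pi$. Their inverses $J$ and $J^*$, extended by zero on $\ker\partial$, are holomorphic in $\omega$ (also at $\omega=0$), and
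\begin{equation}\label{3.4}
\|J\|+\|J^*\|\le C.
\end{equation}

\begin{lemma}\label{l3.1}
If $m$ is large enough, the series $v$ and $B$ for $\cA_M$ define holomorphic functions of $\omega$, $|\omega|<\rho$, and of the variables \eqref{3.2}, continuous up to $|\omega|=\rho$. They satisfy $\cE=0$ and
\begin{equation}\label{3.5}
\|v\|+\|Dv\|=O(\rho^2),\qquad\|p-1\|=O(\rho).
\end{equation}
\end{lemma}
\begin{proof}
In $\cA_M$ one has $f(x+u)=\sum a_N\zeta_Ne^{iNu}$. Thus
\[
\varphi(t)=\sum_Na_N\zeta_Ne^{iNv}\big(e^{iNt\omega(1+\eta)}-1\big).
\]
For $\|v\|\le\rho$ and $\|\eta\|\le1$ all exponents here are bounded, since $M\rho\le2\pi$. Using \eqref{3.2} and $\Lambda t=0$, we obtain for $j=0,1,2$,
\[
\partial_v^j\varphi=O(\rho),\qquad\partial_v^j\Lambda\varphi=O(\rho^2),\qquad\partial_v^j\eps=O(\rho^2).
\]
By \eqref{2.4} and Cauchy's estimate in $\eta$, we conclude that for $\|\eta\|\le1/2$,
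\begin{equation}\label{3.6}
R\text{ and its partial derivatives of order at most two are }O(\rho^2).
\end{equation}
With $v=J\eta$ and $\av\eta=0$, the equation $\Pi\cE=0$ becomes
\[
\eta=-\tfrac16\big[\Pi\big(3\eta^2+R_\eta(J\eta,\eta)\big)+J^*R_v(J\eta,\eta)\big].
\]
By \eqref{3.4} and \eqref{3.6}, for large $m$ the right-hand side is a contraction of a ball $\|\eta\|\le C\rho^2$ into itself. The fixed point is a uniform limit of holomorphic functions and vanishes at $\omega=0$. Its Taylor series therefore gives the formal solution. The argument for \eqref{2.7} gives $\cE=0$, and finally $\|\partial v\|\le M\|v\|=O(\rho)$.
\end{proof}

\subsection{The second variation}
Let $\lambda(\xi)=\Lambda(e^{i\xi t})$ and define
\begin{equation}\label{3.7}
\begin{split}
\Gamma(\xi)&=\frac{i\xi\lambda(\xi)}{e^{-i\xi}-1}+3\lambda(\xi)+\xi\lambda'(\xi),\\
h(\xi)&=\tfrac12F_{\varphi\varphi}(0,0)\big[e^{i\xi t}-1,e^{-i\xi t}-1\big]-\tfrac1{12}\Gamma(\xi)\Gamma(-\xi)=\sum_{k}h_k\xi^{2k}.
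\end{split}
\end{equation}
The function $h$ is even, and its only singularities in $|\xi|<4\pi$ are poles at $\pm2\pi$. By \eqref{2.4}, $\lambda(\pm2\pi)=-18/\pi^2$. Hence these poles are double, with leading terms $-27\pi^{-4}(1\mp\xi/2\pi)^{-2}$, and
\begin{equation}\label{3.8}
(2\pi)^{2k}h_k\underset{k\to\infty}{=}-108\pi^{-4}k+O(1).
\end{equation}
We compare $B$ with the quadratic form
\[
B_0(f)=\sum_{0<|N|\le M}h(N\omega)\,a_Na_{-N}(zw)^{|N|}.
\]

\begin{lemma}\label{l3.2}
Assume \eqref{3.2}, and let $\omega=\rho e^{i\vartheta}$ and $0<|N|,|N'|\le M$. Then
\begin{equation}\label{3.9}
\bigg\|\frac{\partial^2(B-B_0)}{\partial a_N\partial a_{N'}}\bigg\|\le\frac{C\rho}{(\rho+|\sin\vartheta|)^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $g=\sum_{0<|N|\le M}g_N\zeta_N$ with $\|g\|\le1$, and replace $f$ by $f+\tau g$. A dot denotes differentiation at $\tau=0$ with $v$ and $\eta$ held fixed. Let $\delta$ be the $\tau$-derivative of the solution $v$. Since $\cE=0$ for all small $\tau$,
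\begin{equation}\label{3.10}
\frac{d^2B}{d\tau^2}\Big|_{\tau=0}=\av{\ddot\cL}+\av{\delta\dot\cE},\qquad\cH\delta+\dot\cE=0,
\end{equation}
where $\cH$ is the linearization of $\cE$ in $v$.

We solve the second equation by the factorization of \cite{LM01}. The operator $\cH$ has the form
\[
\cH\delta=\beta\delta_++\beta_-\delta_-+\widetilde\beta\delta,\qquad\beta=\omega^{-1}\cL_{v\eta}-\omega^{-2}\cL_{\eta\eta},
\]
and the chain rule gives $\cH p=\partial\cE=0$. Writing $\delta=p\psi$, we obtain
\[
p\cH(p\psi)=D^*(\alpha D\psi),\qquad\alpha=(\cL_{\eta\eta}-\omega\cL_{v\eta})\,pp_+=6+O(\rho),
\]
by \eqref{3.5} and \eqref{3.6}. We increase $m$, if necessary, so that $p$, $\alpha$, and $\av{\alpha^{-1}}$ have uniformly bounded inverses. Next, $\partial\dot\cL=p\dot\cL_v+\dot\cL_\eta Dp$ implies
\[
p\dot\cE=\partial\dot\cL+D^*(p_+\dot\cL_\eta)=D^*G,\qquad G=J^*\partial\dot\cL+p_+\dot\cL_\eta.
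\]
Thus $\alpha D\psi+G$ belongs to $\ker D^*=\ker\partial$. The condition $\av{D\psi}=0$ identifies this element as $\av{\alpha^{-1}G}/\av{\alpha^{-1}}$. As $\av{\delta\dot\cE}=\av{GD\psi}$, formula \eqref{3.10} becomes
\begin{equation}\label{3.11}
\frac{d^2B}{d\tau^2}\Big|_{\tau=0}=\av{\ddot\cL}-\av{\alpha^{-1}G^2}+\frac{\av{\alpha^{-1}G}^2}{\av{\alpha^{-1}}}.
\end{equation}

We now estimate the terms. Put $\chi(t)=\sum g_N\zeta_N(e^{iN\omega t}-1)$. By \eqref{3.5}, the factors $e^{iNv}$ and $e^{iNt\omega\eta}$ are $1+O(\rho)$ for $|N|\le M$. Hence
\[
\dot\varphi=\chi+O(\rho),\qquad\dot\varphi_\eta=\sum_Ng_N\zeta_N\,iN\omega t\,e^{iN\omega t}+O(\rho).
\]
Moreover, $\varphi$ and $\varphi_\eta$ are $O(\rho)$, while $\eps$ and its derivatives in $\tau$ and $\eta$ are $O(\rho^2)$. Setting $\cK=1+\|J^*\partial\|$, we find
\[
\ddot\cL=F_{\varphi\varphi}(0,0)[\chi,\chi]+O(\rho),\qquad G=G_0+O(\rho\cK),\qquad G_0=\sum_Ng_N\Gamma(N\omega)\zeta_N.
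\]
Here $G_0=O(\cK)$ and $\av{G_0}=0$. So \eqref{3.11} and \eqref{3.7} give
\[
\frac{d^2B}{d\tau^2}\Big|_{\tau=0}=\av{F_{\varphi\varphi}(0,0)[\chi,\chi]}-\tfrac16\av{G_0^2}+O(\rho\cK^2)=2B_0(g)+O(\rho\cK^2).
\]

Finally, $J^*\partial$ multiplies a monomial with $P-Q=\nu\ne0$ by $i\nu\omega/(e^{-i\nu\omega}-1)$. The modulus of this number is at most $C/\min_\pm|\nu\omega\pm2\pi|$. Each of the distances $|\nu\omega\pm2\pi|$ is at least $\rho$ and at least $2\pi|\sin\vartheta|$. Thus $\cK\le C/(\rho+|\sin\vartheta|)$, and \eqref{3.9} follows by polarization.
\end{proof}

\subsection{The expansion of the invariants}
Let $\cN_{n,M}$ be the set of $n$-tuples $\mathbf N=(N_1,\dots,N_n)$ of nonzero integers whose positive entries sum to $M$ and whose negative entries sum to $-M$.

\begin{theorem}\label{t3.3}
Assume Hypothesis \ref{h2.1}, and let $a_N$ be given by \eqref{2.2}. Then, for $k\ge1$,
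\begin{equation}\label{3.12}
\begin{gathered}
c_k=d_k+h_k\sum_{N\ne0}N^{2k}|a_N|^2+r_k,\\
r_k=\sum_{M\ge1}\sum_{n=2}^{2M}\sum_{\mathbf N\in\cN_{n,M}}b_k(\mathbf N)\,a_{N_1}\cdots a_{N_n},
\end{gathered}
\end{equation}
where $|d_k|\le C^k$ and $b_k$ is symmetric in $N_1,\dots,N_n$. For every $A>|a_0|$ there are $C$ and $m$, depending only on $A$, such that for all $k$, $n$, $M$, and $\mathbf N\in\cN_{n,M}$,
\begin{equation}\label{3.13}
|b_k(\mathbf N)|\le C\Big(\frac{M+m}{2\pi}\Big)^{2k}\prod_{i=3}^n\frac{eN_i^4}{A}.
\end{equation}
\end{theorem}
\begin{proof}
In \eqref{3.1}, $d_k=P_{k,0}$ is the coefficient of $\omega^{2k}$ in $F(0,\omega^2e^{2a_0})$, which is holomorphic near $\omega=0$.

Let $M\ge1$ and keep $a_0$ fixed. Rescaling $z$ and $w$ independently commutes with the construction of $B$. Hence $P_{k,M}$ is a linear combination of the monomials $a_{N_1}\cdots a_{N_n}$ with $\mathbf N\in\cN_{n,M}$. We define $b_k(\mathbf N)$ to be the symmetric coefficients of
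\[
Q_{k,M}=P_{k,M}-2h_kM^{2k}a_Ma_{-M}.
\]
This gives \eqref{3.12}.

The integral of the right-hand side of \eqref{3.9} over $\vartheta\in[0,2\pi]$ is bounded independently of $\rho$. Cauchy's formula in $\omega$ therefore yields
\[
|\partial^2Q_{k,M}/\partial a_{N_1}\partial a_{N_2}|\le C\rho^{-2k}\quad\text{on the set \eqref{3.2}}.
\]
This proves \eqref{3.13} for $n=2$. For $n\ge3$, evaluate this second derivative at $f=a_0+\sum_{i=3}^n\tau_i\zeta_{N_i}$, where $|\tau_i|<A/((n-2)N_i^4)$. Cauchy's estimate for $\partial_{\tau_3}\cdots\partial_{\tau_n}$ at $\tau=0$ gives
\[
n!\,|b_k(\mathbf N)|\le C\rho^{-2k}(n-2)^{n-2}\prod_{i=3}^n\frac{N_i^4}A.
\]
Since $(n-2)^{n-2}\le e^{n-2}n!$, this implies \eqref{3.13}.
\end{proof}

\begin{remark}
The curvature is not assumed to be nearly constant. The constant $A$ is arbitrary, and increasing it affects the base $M+m$ in \eqref{3.13} only additively.
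\end{remark}

\section{Growth of the invariants and regularity of the boundary}\label{s4}

A periodic function $g$ belongs to the Gevrey class $G^s$, $s\ge1$, if $\sup|g^{(j)}|\le C^{j+1}(j!)^s$ for some $C$ and all $j$. We say that $\partial\Omega$ is of class $G^s$ if its arclength parametrization is. The class $G^s$ is closed under products, composition, differentiation, integration, and inversion of diffeomorphisms. In view of $d\ell/dx=e^{-2f}$ and $d\theta/dx=e^f$, the boundary is thus of class $G^s$ if and only if $f\in G^s$.

\begin{theorem}\label{t4.1}
Assume Hypothesis \ref{h2.1} and let $s\ge1$. Then $\partial\Omega$ is of class $G^s$ if and only if there is $C$ such that
\begin{equation}\label{4.1}
|c_k|\le C^k((2k)!)^s,\qquad k\ge1.
\end{equation}
In particular, $\partial\Omega$ is real analytic if and only if $|c_k|\le C^k(2k)!$.
\end{theorem}
\begin{proof}
Suppose first that $f\in G^s$. Choose $\sigma>0$, and then $A>|a_0|$, so that
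\[
\sum_NN^4e^{\sigma|N|^{1/s}}|a_N|\le A/(2e).
\]
One has $y^{2k}\le C^k((2k)!)^se^{2\sigma y^{1/s}}$ for $y\ge0$, and $2(M+m)^{1/s}\le2m^{1/s}+\sum_i|N_i|^{1/s}$ on $\cN_{n,M}$. By \eqref{3.13}, the terms of degree $n$ in $r_k$ therefore sum to at most $C^k((2k)!)^s2^{2-n}$ in absolute value. The quadratic term in \eqref{3.12} is bounded in the same way, using \eqref{3.8}. This proves \eqref{4.1}.

Conversely, assume \eqref{4.1}. For an integer $K\ge1$ let
\[
E(y)=\sum_{j=0}^K\frac{y^j}{(j!)^s}.
\]
The binomial formula shows that $E(y+y')\le E(y)E(y')$ for $y,y'\ge0$. For $0\le\sigma\le1$ define
\[
X(\sigma)=\bigg(\sum_{N\ne0}N^{10}E(\sigma|N|)^2|a_N|^2\bigg)^{1/2}.
\]
Since $f$ is smooth, $X$ is finite and continuous, and $X_0=X(0)$ does not depend on $K$. Put $X_*=2X_0+2$, and fix $A>\max(|a_0|,4eX_*)$ in Theorem \ref{t3.3}. We claim that there is $\sigma_0>0$, independent of $K$, such that
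\begin{equation}\label{4.2}
\sigma\le\sigma_0\ \text{ and }\ X(\sigma)\le X_*\quad\text{imply}\quad X(\sigma)\le X_*-1.
\end{equation}
In the proof of \eqref{4.2}, all constants are independent of $K$ and $\sigma$.

Introduce the even polynomial
\[
W(y)=\tfrac12y^{10}\big(E(\sigma y)^2+E(-\sigma y)^2\big)=\sum_{k\ge5}W_ky^{2k}.
\]
Then $W_5=1$ and
\begin{equation}\label{4.3}
0\le W_{5+j}\le\frac{(2^s\sigma)^{2j}}{((2j)!)^s},\qquad
\tfrac12y^{10}E(\sigma y)^2\le W(y)\le y^{10}E(\sigma y)^2\quad(y\ge0).
\end{equation}

We first estimate the remainders $r_k$. By symmetry, at the cost of a factor $n^2$ we may restrict the sum in \eqref{3.12} to tuples in which $N_1$ is the largest entry and $N_2$ the smallest. Then $M\le nN_1$ and $M\le n|N_2|$. Applying submultiplicativity separately to the positive and to the negative entries, we get
\[
W(M+m)\le Cn^{10}N_1^5|N_2|^5\prod_{i=1}^nE(\sigma|N_i|).
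\]
Once $N_3,\dots,N_n$ are fixed, so is $N_1+N_2$. By the Cauchy--Schwarz inequality, the sum over $N_1,N_2$ then contributes at most $X(\sigma)^2$. Each of the remaining sums contributes at most
\[
\frac eA\sum_{N\ne0}N^4E(\sigma|N|)|a_N|\le\frac{2eX(\sigma)}A\le\frac12.
\]
Since $\sum_nn^{12}2^{2-n}<\infty$, estimate \eqref{3.13} gives, for some $C_1\ge1$,
\begin{equation}\label{4.4}
\sum_kW_k(2\pi)^{2k}|r_k|\le C_1X(\sigma)^2.
\end{equation}

By \eqref{3.8} we may choose $k_0>5$ with $-(2\pi)^{2k}h_k\ge4C_1$ for all $k\ge k_0$. Multiply \eqref{3.12} by $W_k(2\pi)^{2k}$ and sum over $k\ge k_0$. By \eqref{4.1} and \eqref{4.3}, the terms $c_k$ and $d_k$ contribute $O(\sigma^2)$ for small $\sigma$. Thus
\[
4C_1\sum_{k\ge k_0}W_k\sum_{N\ne0}N^{2k}|a_N|^2\le C_1X(\sigma)^2+O(\sigma^2).
\]
Extended over all $k\ge5$, the double sum is at least $\frac12X(\sigma)^2$. The finitely many terms with $k<k_0$ add up to $X_0^2+O(\sigma^2)$, because $f$ is smooth. We conclude that
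\[
X(\sigma)^2\le4X_0^2+O(\sigma^2),
\]
which proves \eqref{4.2}.

By continuity in $\sigma$, \eqref{4.2} gives $X(\sigma_0)\le X_*$ for every $K$. Hence
\[
|N|^j|a_N|\le X_*\sigma_0^{-j}(j!)^s|N|^{-5},\qquad j\ge0,\ N\ne0,
\]
and summation over $N$ shows that $f\in G^s$.
\end{proof}

\section{The inverse spectral problem}\label{s5}

We now drop the normalization of the size of $\Omega$. Fix either the Dirichlet or the Neumann boundary condition, let $\mu_j$ be the eigenvalues of $-\Delta$ in $\Omega$, and let
\[
\mathfrak w(t)=\sum_j\cos\big(t\mu_j^{1/2}\big)
\]
be the wave trace. Two domains are \emph{isospectral} if they have the same $\mu_j$, with multiplicities. They then have the same perimeter, by the short-time expansion of the heat trace.

\subsection{Singularities of the wave trace}
We use the following known facts.

\begin{theorem}\label{t5.1}
Assume Hypothesis \ref{h2.1}.

\noindent$(i)$ {\rm(\cite{AM77}, \cite{GM79}).} The singular support of $\mathfrak w$ in $(0,L)$ is contained in the closure of the set of lengths of periodic billiard trajectories, iterates included.

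\noindent$(ii)$ {\rm(\cite[Sect.\ 6]{MM82}).} Let $q$ be sufficiently large, and suppose that the only periodic trajectories with length in some neighborhood of $I_q$ are simple $q$-gons. Then $I_q$ meets the singular support of $\mathfrak w$.
\end{theorem}

Part $(ii)$ is the local form of the result of \cite{MM82}. There the contribution of the simple $q$-gons to $\mathfrak w$ is written, for all large $q$, as an oscillatory integral over $\partial\Omega$ whose principal amplitude is positive up to a constant Maslov factor. Such an integral is not smooth, by Soga's theorem \cite{So81}; see also the account in \cite{HZ22}. The noncoincidence condition of \cite{MM82} serves only to provide the neighborhood in $(ii)$ for every large $q$. The next lemma will provide it for most $q$, with no assumption.

\begin{lemma}\label{l5.2}
Assume Hypothesis \ref{h2.1}. There is a compact set $Z\subset\bbR$ with the following properties.

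\noindent$(i)$ Every periodic trajectory of length at most $L$ either is a simple $q$-gon for some $q$, or has its length in $Z$.

\noindent$(ii)$ For each $\delta>0$, the set $Z$ can be covered by $O(r^{-\delta})$ intervals of length $r$, as $r\downarrow0$.
\end{lemma}
\begin{proof}
Consider a periodic trajectory of length at most $L$, with $n$ chords of lengths $\ell_j$, the shortest being $\ell_0$. Let $\vartheta_j\in(0,\pi)$ be the angle between the $j$th chord and the positively oriented tangent at its initial point. Since $\kappa$ is smooth and positive, $\ell_j$ is comparable to $\min(\vartheta_j,\pi-\vartheta_j)$. Moreover, if $\vartheta_j$ is small, then $\vartheta_{j+1}\le\vartheta_j(1+C\ell_j)$, and the arc cut off by the chord has length at most $\ell_j(1+C\vartheta_j^2)$.

Suppose that $\ell_0$ is sufficiently small. After reversing the trajectory, if necessary, we have $\vartheta_0\le C\ell_0$. Since $\sum\ell_j\le L$, induction gives $\vartheta_j\le Ce^{CL}\ell_0$ for all $j$. The total length of the arcs is a positive multiple of $L$, and it is at most $L(1+C'\ell_0^2)$. So it equals $L$, and the trajectory is a simple $n$-gon. Each arc is $O(\ell_0)$, so we also get $\ell_0\ge c/n$.

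Since always $\ell_0\le L/n$, there is $n_0$ such that every trajectory under consideration with $n\ge n_0$ is a simple $n$-gon. Let $Z$ be the set of lengths of those with $n<n_0$. Their chords are bounded below, by the preceding paragraph. Thus $Z$ is compact and consists of critical values of finitely many perimeter functions, taken on compact subsets of $(\partial\Omega)^n$ near which these functions are $C^\infty$.

By \cite{Yo83}, the critical values of a $C^l$ function on a closed ball in $\bbR^n$ can be covered by $O(r^{-n/l})$ intervals of length $r$. As $l$ is arbitrary, $(ii)$ follows.
\end{proof}

\begin{theorem}\label{t5.3}
Let $\Omega$ and $\Omega'$ satisfy Hypothesis \ref{h2.1} and be isospectral. Then $\gamma=\gamma'$ and $c_k=c_k'$ for all $k\ge1$.
\end{theorem}
\begin{proof}
Primes refer to $\Omega'$, and $L=L'$. By \eqref{1.1} and \eqref{2.1}, for large $q$ the interval $I_q$ is at distance at least $cq^{-3}$ from all $I_j$ with $j\ne q$. Call $q$ \emph{good} if $I_q$ is disjoint from $Z\cup Z'$. By Lemma \ref{l5.2}, $Z\cup Z'$ is covered by $O(Q^{1/2})$ intervals of length $Q^{-4}$. Each of them meets at most one $I_q$ with $Q\le q\le2Q$, if $Q$ is large. Hence all but $O(Q^{1/2})$ of these $q$ are good. In particular, there are infinitely many pairs of consecutive good integers.

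For large good $q$, Theorem \ref{t5.1}\,$(ii)$ shows that $\mathfrak w=\mathfrak w'$ is singular at a point of $I_q$. The set $Z'\cup\bigcup_jI'_j$ is relatively closed in $(0,L)$. By Theorem \ref{t5.1}\,$(i)$ applied to $\Omega'$, the singular point therefore lies in $I'_{q'}$ for some $q'$.

It follows from \eqref{1.1} and \eqref{2.1} that $q'$ is comparable to $q$, and that $T_q-T'_{q'}=O(q^{-n})$ for every $n$. Since $(L-T_q)^{-1/2}=\gamma^{-1/2}q+O(q^{-1})$, and likewise for $\Omega'$, we obtain
\[
q'=(\gamma'/\gamma)^{1/2}q+O(q^{-1}).
\]
Applying this to consecutive good integers shows that $(\gamma'/\gamma)^{1/2}$ is a positive integer. Thus $\gamma'\ge\gamma$, and by symmetry $\gamma'=\gamma$. Consequently $q'=q$ for all large good $q$. The two expansions \eqref{1.1} then agree to all orders along an infinite sequence, so their coefficients coincide.
\end{proof}

\subsection{Hearing analyticity}
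Combining Theorems \ref{t4.1} and \ref{t5.3} gives our main result.

\begin{theorem}\label{t5.4}
Let $\Omega$ and $\Omega'$ be bounded convex planar domains with $C^\infty$ boundaries of positive curvature. Suppose that they have the same Dirichlet spectrum, or the same Neumann spectrum. If $\partial\Omega$ is real analytic, then $\partial\Omega'$ is real analytic. More generally, for every $s\ge1$, $\partial\Omega$ is of class $G^s$ if and only if $\partial\Omega'$ is.
\end{theorem}

In particular, no modification confined to a proper part of the boundary of an analytic convex drum can preserve both its spectrum and Hypothesis \ref{h2.1}:

\begin{corollary}\label{c5.5}
In the setting of Theorem \ref{t5.4}, let $\partial\Omega$ be real analytic. If the two curvatures, as functions of arclength, have the same Taylor series at some pair of points, then $\Omega$ and $\Omega'$ are congruent. If the two boundaries share an arc, then $\Omega=\Omega'$.
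\end{corollary}
\begin{proof}
By Theorem \ref{t5.4}, both arclength parametrizations are real analytic on $\bbR$. The assertions follow from the identity theorem.
\end{proof}

\begin{remark}
$(i)$ When the uniqueness theorems of \cite{Ze00}, \cite{Ze09} are applied to convex domains of positive curvature, only one of the two domains needs to be assumed analytic. The other may be merely $C^\infty$, subject to the remaining hypotheses of those theorems.

$(ii)$ A domain which satisfies Hypothesis \ref{h2.1} and is isospectral to an ellipse, of any eccentricity, has real analytic boundary.

$(iii)$ Theorem \ref{t4.1} also has a purely dynamical consequence. If two domains satisfying Hypothesis \ref{h2.1} have $T_q=T'_q$ for infinitely many $q$, then their boundaries belong to the same Gevrey classes. In particular, the marked length spectrum determines analyticity.
\end{remark}

\end{document}
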